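# Irregular primes and complete families of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng, Galatius and Venkatesh proved that primes dividing the numerator of $\zeta(1-2k)$ divide certain Chern numbers of complete families of abelian varieties defined over $\mathbb Q$. We prove this divisibility over $\mathbb C$, for primes $p>4k$ and families with a level structure prime to $p$. For instance, $691$ divides the Chern number $s_{11}$ of the Hodge bundle on every compact $11$-dimensional subvariety of $\mathcal A_{g,3}(\mathbb C)$. The congruence fails for topological cycles, and also for algebraic cycles in positive characteristic. The proof combines the Galois action on symplectic $K$-theory with an obstruction to algebraicity from integral $p$-adic Hodge theory. As an application, the integral Hodge conjecture fails modulo torsion for complete intersections in Siegel modular varieties.

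**Contents**

1. Introduction
2. Chern numbers of Hodge bundles: the known picture
3. An obstruction to algebraicity
4. Divisibility over the complex numbers

A. Notation

## 1 Introduction

Let $A\to S$ be an abelian scheme over a smooth projective variety, with Hodge bundle $\mathbb E$. We write $s_d(\mathbb E)=d!\,\mathrm{ch}_d(\mathbb E)$ for the sum of the $d$-th powers of the Chern roots. It is an integral polynomial in the Chern classes. If $A$ is the Jacobian of a family of smooth curves, then Mumford's Riemann–Roch computation [Mum] gives

$$s_{2k-1}(\mathbb E)=\frac{B_{2k}}{2k}\,\kappa_{2k-1}=-\zeta(1-2k)\,\kappa_{2k-1} \tag{1}$$

in rational cohomology, where $\kappa_{2k-1}$ is an integral class. The degree of $s_{2k-1}(\mathbb E)$ on any cycle is then a multiple of the numerator of $\zeta(1-2k)$. The first interesting case is $\zeta(-11)=691/32760$.

For a general abelian scheme there is no class $\kappa_{2k-1}$. Nevertheless, the following was discovered in [FGV, §1.1].

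**Theorem 1.1** (Feng–Galatius–Venkatesh). *Let $A\to S$ be a principally polarised abelian scheme, where $S$ is smooth and projective of dimension $2k-1$ over $\mathbb Q$. Every prime $p>2k$ which divides the numerator of $\zeta(1-2k)$ divides $\deg s_{2k-1}(\mathbb E)$.*

The proof is arithmetic. The symplectic $K$-group $\mathrm{KSp}_{4k-2}(\mathbb Z;\mathbb Z_p)$ is a non-split extension of Galois modules, and a family over $\mathbb Q$ violating the theorem would split it. This argument depends on the field of definition, because the extension modulo $p$ does split over a number field. It leaves the following questions open.

(a) Does the divisibility hold for families over $\mathbb C$?

(b) Is there an obstruction to representing classes in $\mathrm{KSp}_{4k-2}(\mathbb Z;\mathbb Z_p)$ by complex algebraic families?

(c) Can the divisibility be explained by an identity which, like (1), is valid in every characteristic?

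Our main result responds to (a). It is proven in Subsection 4.1.

**Theorem 1.2.** *Let $p>4k$ be a prime dividing the numerator of $\zeta(1-2k)$. Let $S$ be a smooth connected projective variety over $\mathbb C$, and $A\to S$ an abelian scheme of relative dimension $g$. Assume that one of the following holds.*

*(i) For some $N\ge3$ prime to $p$, the monodromy group of $A[N]$ has order prime to $p$.*

*(ii) We have $2g+1<p$.*

*Then for every algebraic cycle $Y$ of dimension $2k-1$ on $S$,*

$$\deg\big(s_{2k-1}(\mathbb E)\cap Y\big)\equiv0\pmod p.$$

In particular, $p$ divides every Chern number of the family which has $s_{2k-1}(\mathbb E)$ as a factor. Condition (i) holds for every family with a level $N$ structure, for arbitrary $g$.

Theorem 1.2 follows from a finer statement about the Siegel modular variety $\mathcal A_{g,N}$, which answers (b).

**Theorem 1.3.** *Let $p>4k$ be a prime dividing the numerator of $\zeta(1-2k)$, and let $N\ge3$ be prime to $p$. The class in $\mathrm{KSp}_{4k-2}(\mathbb Z;\mathbb Z_p)$ of any complete $(2k-1)$-dimensional subvariety of $\mathcal A_{g,N,\mathbb C}$ is divisible by $p$.*

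The answer to (c) is negative, as Proposition 2.4 shows. There is no topological explanation either, and this has the following consequence.

**Corollary 1.4.** *Let $g\ge49$. Let $X$ be a general $23$-dimensional linear section of the Satake compactification of a connected component of $\mathcal A_{g,3,\mathbb C}$. Then $X$ is smooth and projective, and $H^{24}(X,\mathbb Q)$ is spanned by algebraic classes. The algebraic classes have index divisible by $691$ in $H^{24}(X,\mathbb Z)/\mathrm{torsion}$.*

The examples of Kollár [Kol] and Totaro [Tot13], for which the integral Hodge conjecture also fails modulo torsion, rely on a degeneration. Here the obstruction comes from the good reduction of the ambient moduli space.

One observation underlies all of these results. A cycle of dimension $d$ specialises to a proper $d$-dimensional scheme in characteristic $p$, and such a scheme has no $\mathbb F_p$-cohomology above degree $d$. So the cycle pairs trivially with every class of degree $2d$ coming from the special fibre. This remains true however ramified its field of definition may be. When $2d<p-1$, we deduce that the span of the cycle classes has no unramified subquotient (Theorem 3.5).

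The idea of playing a mod $p$ invariant of the special fibre against a global Galois action is due to Bloch–Esnault [BE], who applied it to the coniveau filtration. It was developed further by Totaro [Tot16]. Farb–Kisin–Wolfson [FKW] brought prismatic cohomology to bear on related questions.

Theorem 1.2 has two restrictions which Theorem 1.1 does not. The first is the bound $p>4k$, which holds for all prime factors of the numerator when $k\le15$. The second is the monodromy hypothesis for large $g$. We do not know whether they can be removed.

*Cohomological conventions.* Cohomology of schemes is étale cohomology. Homology with $\mathbb Z/p^n$-coefficients is its dual, and homology with $\mathbb Z_p$-coefficients is the inverse limit. We fix $\bar{\mathbb Q}\subset\mathbb C$ and use the comparison with singular homology without comment. A *constituent* of a representation is a Jordan–Hölder factor.

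## 2 Chern numbers of Hodge bundles: the known picture

### 2.1 Feng–Galatius–Venkatesh's extension

**Situation 2.1.** We fix $k\ge1$ and put $d=2k-1$. We let $p>4k$ be a prime dividing the numerator of $\zeta(1-2k)$. Note that $0<2d<p-1$.

The homology of $\mathrm{Sp}_{2g}(\mathbb Z)$ is that of the moduli stack $\mathcal A_{g,\bar{\mathbb Q}}$. With $\mathbb Z_p$-coefficients it therefore carries an action of $G_{\mathbb Q}=\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$, compatible with stabilisation in $g$. The group

$$V=\mathrm{KSp}_{2d}(\mathbb Z;\mathbb Z_p)$$

carries a Galois action as well. Everything we need to know about $V$ is contained in the next statement. Parts (a) and (b) are the main theorem of [FGV], together with the description of the kernel in §1.1 of that paper. For (c) see [FGV, §1.1 and §8].

**Theorem 2.2** (Feng–Galatius–Venkatesh). *In Situation 2.1 the following hold.*

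*(a) There is an exact sequence of Galois modules*

$$0\to V_0\to V\xrightarrow{\,c_H\,}\mathbb Z_p(d)\to0. \tag{2}$$

*The group $V_0\simeq K_{2d}(\mathbb Z;\mathbb Z_p)$ is finite and non-zero, and has trivial Galois action.*

*(b) The action factors through the Galois group $\Gamma$ over $\mathbb Q$ of the union of the $p$-Hilbert class fields of the fields $\mathbb Q(\mu_{p^n})$. The sequence (2) is initial among extensions of $\mathbb Z_p(d)$ by a trivial module, taken in the category of $p$-complete continuous $\Gamma$-modules.*

*(c) There is an equivariant surjection $\rho\colon H_{2d}(\mathrm{Sp}_\infty(\mathbb Z),\mathbb Z_p)\to V$, such that $c_H\circ\rho$ is given by pairing with $\mathrm{ch}_d(\mathbb E)$.*

The class of a complete subvariety of $\mathcal A_{g,N,\mathbb C}$ in Theorem 1.3 is, by definition, the image of its fundamental class under $\rho$.

For a non-zero homomorphism $h\colon V_0\to\mathbb F_p$, let $V_h$ be the reduction modulo $p$ of the pushout of (2) along $h$. Since $\mathbb Z_p(d)$ is torsion-free, we have an exact sequence

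$$0\to\mathbb F_p\to V_h\to\mathbb F_p(d)\to0. \tag{3}$$

**Lemma 2.3.** *(a) Every non-zero $G_{\mathbb Q}$-stable subspace of $V_h$ contains the trivial subrepresentation $\mathbb F_p$.*

*(b) An element of $V$ which maps to zero in every $V_h$ belongs to $pV$.*

*Proof.* A stable line other than $\mathbb F_p$ would yield an equivariant retraction $V_h\to\mathbb F_p$. The pushout of (2) along $h$ would then split. So (2) would admit two morphisms to the split extension $\mathbb F_p\oplus\mathbb Z_p(d)$, restricting on $V_0$ to $h$ and to $0$. This contradicts Theorem 2.2(b), and proves (a).

There is at least one $h$, because $V_0\ne0$. An element as in (b) therefore has zero image in $\mathbb F_p(d)$, and its class modulo $p$ lies in $V_0/p$. This class is killed by every $h$, so it vanishes. ∎

### 2.2 Moret-Bailly's families

The following families were constructed by Moret-Bailly [MB] for $d=1$, and studied in higher dimensions by Rössler–Schröer [RS]. We compute their Chern numbers.

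**Proposition 2.4.** *For every prime $\ell$ and every $d\ge1$ there is an abelian scheme $A$ over $\mathbb P^d_{\bar{\mathbb F}_\ell}$, such that $A[N]$ is constant for all $N$ prime to $\ell$, and*

$$\deg s_d(\mathbb E)=\ell^d-1.$$

*Proof.* Let $B$ be the constant family with fibre $E^{d+1}$, where $E$ is a supersingular elliptic curve. Its Frobenius kernel is $\alpha_\ell^{d+1}$, which is also the Frobenius kernel of the vector group $\mathcal O^{d+1}$. The tautological inclusion $\mathcal O(-1)\subset\mathcal O^{d+1}$ therefore embeds

$$H=\ker\big(\mathrm{Frob}\colon\mathcal O(-1)\to\mathcal O(-\ell)\big)$$

into $B$. We put $A=B/H$. Then $A[N]=B[N]$ for $N$ prime to $\ell$.

The Lie complex of $H$ may be computed from either of the smooth resolutions $B\to A$ and $\mathcal O(-1)\to\mathcal O(-\ell)$. Hence

$$[\mathrm{Lie}\,B]-[\mathrm{Lie}\,A]=[\mathcal O(-1)]-[\mathcal O(-\ell)]$$

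in $K_0(\mathbb P^d)$. Dualising gives $[\mathbb E]=(d+1)-[\mathcal O(1)]+[\mathcal O(\ell)]$, and the formula follows. ∎

Thus Theorem 1.2 is false in characteristic $\ell$ whenever $\ell^d\not\equiv1\pmod p$. For $p=691$ and $d=11$, this covers every prime $\ell\not\equiv1\pmod{691}$.

## 3 An obstruction to algebraicity

This section concerns arbitrary varieties with good reduction.

**Situation 3.1.** Let $p$ be an odd prime, $W=W(\bar{\mathbb F}_p)$ and $F=W[1/p]$. We choose an algebraic closure $\bar F$, with completion $C$, and put $I=\mathrm{Gal}(\bar F/F)$. We also choose a compatible system of $p$-power roots of $p$, and denote its stabiliser by $I_\infty\subset I$. This system defines an element $p^\flat$ of the tilt $C^\flat$, and hence an embedding

$$R=\bar{\mathbb F}_p[[u]]\to\mathcal O_C^\flat,\qquad u\mapsto p^\flat.$$

### 3.1 Frobenius modules of small height

A *Frobenius module of height $\le e$* is a finite free $R$-module $M$ with a Frobenius-semilinear endomorphism $\varphi$, such that $u^e$ kills the cokernel of the linearisation $\Phi\colon\varphi^*M\to M$. We put

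$$T(M)=(M\otimes_RC^\flat)^{\varphi=1}.$$

The group $I_\infty$ is the absolute Galois group of $R[1/u]$. By [Fon, A1.2], the assignment $M[1/u]\mapsto T(M)$ is an exact, rank-preserving equivalence from étale $\varphi$-modules over $R[1/u]$ to finite-dimensional continuous $\mathbb F_p$-representations of $I_\infty$.

A module of rank one has a generator $m$ with $\varphi(m)=u^am$ for some $a\ge0$, since every unit of $R$ is a $(p-1)$-st power. The line $T(M)$ is spanned by $u^{-a/(p-1)}m$, so

$$T(M)\simeq\mathbb F_p(-a). \tag{4}$$

This representation of $I_\infty$ is trivial precisely when $p-1$ divides $a$.

**Lemma 3.2.** *If $M$ has height $\le p-2$, then $T(M)/M^{\varphi=1}$ has no trivial constituent.*

*Proof.* A composition series of $T(M)$ corresponds to a filtration of $M[1/u]$. Intersecting with $M$ gives a filtration by saturated $\varphi$-stable submodules. The map $u^{p-2}\Phi^{-1}\colon M\to\varphi^*M$ respects this filtration. So the graded pieces are again of height $\le p-2$.

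Consider a graded piece corresponding to a trivial constituent. Its exponent in (4) satisfies $0\le a\le p-2$ and is divisible by $p-1$. Hence $a=0$, and $\varphi$ is bijective on the reduction of this piece modulo $u$.

For a finite-dimensional $\bar{\mathbb F}_p$-vector space with a Frobenius-semilinear endomorphism $\varphi$, the map $\varphi-1$ is surjective. Taking fixed vectors is therefore exact on such spaces. It follows that the number of trivial constituents of $T(M)$ is at most $\dim_{\mathbb F_p}(M/uM)^{\varphi=1}$.

On $uM$ the map $1-\varphi$ has the inverse $\sum_{n\ge0}\varphi^n$. Thus $M^{\varphi=1}\simeq(M/uM)^{\varphi=1}$. The trivial subrepresentation $M^{\varphi=1}\subset T(M)$ therefore accounts for all trivial constituents. ∎

### 3.2 Classes coming from the special fibre

For a proper $W$-scheme $\mathcal Y$, proper base change gives a map

$$\mathrm{sp}\colon H^i(\mathcal Y_{\bar{\mathbb F}_p},\mathbb F_p)\simeq H^i(\mathcal Y,\mathbb F_p)\to H^i(\mathcal Y_{\bar F},\mathbb F_p),$$

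whose image is fixed by $I$. The next proposition is in essence a consequence of Fontaine–Messing theory [FM]; see also [LL] for a prismatic study of $\mathrm{sp}$. We derive the form we need from [BS].

**Proposition 3.3.** *Let $\mathcal Y$ be smooth and proper over $W$. The following representations of $I_\infty$ have no trivial constituent:*

*(a) the cokernel of $\mathrm{sp}$ in degree $i\le p-3$;*

*(b) the group $H^i(\mathcal Y_{\bar F},\mathbb F_p(-r))$, for $r\ge1$ and $i+r\le p-3$.*

*Proof.* Let $\Delta$ be the prismatic complex of sheaves on the $p$-adic completion of $\mathcal Y$, relative to the Breuil–Kisin prism $(W[[u]],(u-p))$. Put $D=R\Gamma(\Delta/p)$, where the quotient is derived. This is a perfect complex of $R$-modules with a semilinear endomorphism $\varphi$. Let $M$ be the quotient of $H^i(D)$ by its torsion submodule.

We first show that $M$ has height $\le i+1$. By [BS, Corollary 15.5], multiplication by $(u-p)^j$ on $\tau^{\le j}\Delta$ factors through the linearised Frobenius $\tau^{\le j}\varphi^*\Delta\to\tau^{\le j}\Delta$. Take $j=i+1$. The complex $(\tau^{\ge i+2}\Delta)/p$ is concentrated in degrees $\ge i+1$, so

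$$H^i\big(R\Gamma((\tau^{\le i+1}\Delta)/p)\big)=H^i(D).$$

The same holds after pullback along the Frobenius of $W[[u]]$, which is finite flat. Hence $u^{i+1}$ kills the cokernel of $\varphi^*H^i(D)\to H^i(D)$.

Next we use base change and the étale comparison theorem [BS, Theorem 1.8, Theorem 9.1 and Remark 9.3]. They give compatible $I_\infty$-equivariant equivalences

$$R\Gamma(\mathcal Y_{\bar{\mathbb F}_p},\mathbb F_p)\simeq(D\otimes_R\mathcal O_C^\flat)^{\varphi=1},\qquad R\Gamma(\mathcal Y_{\bar F},\mathbb F_p)\simeq(D\otimes_RC^\flat)^{\varphi=1}, \tag{5}$$

where fixed points are derived. The natural map between the right-hand sides corresponds to $\mathrm{sp}$. Since $\varphi-1$ is surjective on finite-dimensional $C^\flat$-vector spaces, the second equivalence yields

$$H^i(\mathcal Y_{\bar F},\mathbb F_p)\simeq T(M).$$

Both maps in

$$H^i(D^{\varphi=1})\to H^i(D)^{\varphi=1}\to M^{\varphi=1}$$

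are surjective. For the first, this follows from the long exact sequence. For the second, the torsion submodule of $H^i(D)$ is finite-dimensional over $\bar{\mathbb F}_p$, so $\varphi-1$ is surjective on it.

The map $D\to D\otimes_RC^\flat$ factors through $D\otimes_R\mathcal O_C^\flat$. By (5), the image of $\mathrm{sp}$ therefore contains $M^{\varphi=1}$. As $i+1\le p-2$, Lemma 3.2 gives (a).

For (b), let $M'$ be the module $M$ with the endomorphism $u^r\varphi$. By (4) we have $T(M')\simeq T(M)(-r)$. The height of $M'$ is at most $i+1+r\le p-2$. Moreover $M'$ has no non-zero fixed vector, because $u^r\varphi$ strictly increases $u$-divisibility. Lemma 3.2 applies once more. ∎

### 3.3 The span of the cycle classes

**Situation 3.4.** Let $\mathcal X$ be smooth and proper over $W$. Let $\mathcal D=\bigcup_j\mathcal D_j$ be a relative strict normal crossings divisor, so that each intersection $\mathcal D_J=\bigcap_{j\in J}\mathcal D_j$ is smooth and proper over $W$. We put $U=(\mathcal X\setminus\mathcal D)_{\bar F}$ and denote by

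$$\mathrm{Alg}_d(U)\subset H_{2d}(U,\mathbb F_p)$$

the span of the images of $H_{2d}(Y,\mathbb F_p)$, for all complete $d$-dimensional subvarieties $Y\subset U$. This subspace is stable under $I$.

**Theorem 3.5.** *In Situation 3.4, assume that $0<2d<p-1$. Then the representation $\mathrm{Alg}_d(U)$ of $I$ has no trivial constituent.*

*Proof.* Let $P\subset H^{2d}(U,\mathbb F_p)$ be the image of $H^{2d}(\mathcal X,\mathbb F_p)$.

**Claim 3.6.** *The subspace $P$ is orthogonal to $\mathrm{Alg}_d(U)$.*

*Proof.* A complete $d$-dimensional subvariety $Y\subset U$ is defined over some finite extension $L/F$. Let $\mathcal Z$ be its closure in $\mathcal X_{\mathcal O_L}$. The special fibre $\mathcal Z_0$ is proper of dimension $d$ over $\bar{\mathbb F}_p$. Restriction from $\mathcal X$ to $Y$ factors through

$$H^{2d}(\mathcal Z,\mathbb F_p)\simeq H^{2d}(\mathcal Z_0,\mathbb F_p).$$

The map $\varphi-1$ is surjective on the finite-dimensional space $H^{2d-1}(\mathcal Z_0,\mathcal O)$. The Artin–Schreier sequence thus embeds $H^{2d}(\mathcal Z_0,\mathbb F_p)$ into $H^{2d}(\mathcal Z_0,\mathcal O)$. This group vanishes, since $2d>d$. ∎

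**Claim 3.7.** *The quotient $H^{2d}(U,\mathbb F_p)/P$ has no trivial constituent.*

*Proof.* It is enough to check this after restriction to $I_\infty$. By purity, the Leray spectral sequence of $U\subset\mathcal X_{\bar F}$ reads

$$E_2^{i,r}=\bigoplus_{|J|=r}H^i(\mathcal D_{J,\bar F},\mathbb F_p(-r))\Longrightarrow H^{i+r}(U,\mathbb F_p).$$

So $H^{2d}(U,\mathbb F_p)/P$ has an equivariant filtration whose graded pieces are subquotients of

$$H^{2d}(\mathcal X_{\bar F},\mathbb F_p)/\mathrm{im}(\mathrm{sp})\qquad\text{and}\qquad E_2^{2d-r,r}\quad(r\ge1).$$

Both $2d$ and $p-1$ are even, so $2d\le p-3$. Proposition 3.3 applies to each of these groups. ∎

By Claim 3.6, $\mathrm{Alg}_d(U)$ embeds into the dual of $H^{2d}(U,\mathbb F_p)/P$. The theorem now follows from Claim 3.7. ∎

**Remark 3.8.** No condition was imposed on the ramification of $L$ or on the singularities of $\mathcal Z$. We applied $p$-adic Hodge theory only to the ambient space. This is why the field of definition of the cycle plays no role in what follows.

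## 4 Divisibility over the complex numbers

### 4.1 Complete subvarieties of Siegel modular varieties

We return to Situation 2.1. For $N\ge3$, let $\mathcal A_{g,N}$ be the moduli scheme over $\mathbb Z[1/N]$ of principally polarised abelian varieties with a basis of the $N$-torsion. The basis is required to be symplectic with respect to some primitive $N$-th root of unity. With this convention $G_{\mathbb Q}$ acts on the homology of the disconnected variety $\mathcal A_{g,N,\bar{\mathbb Q}}$, and we have an equivariant map

$$\rho_N\colon H_{2d}(\mathcal A_{g,N,\bar{\mathbb Q}},\mathbb Z_p)\to H_{2d}(\mathrm{Sp}_\infty(\mathbb Z),\mathbb Z_p)\xrightarrow{\rho}V.$$

*Proof of Theorem 1.3.* Let $Z\subset H_{2d}(\mathcal A_{g,N,\bar{\mathbb Q}},\mathbb Z_p)$ be the $\mathbb Z_p$-span of the classes of complete $d$-dimensional subvarieties defined over $\bar{\mathbb Q}$. It is stable under $G_{\mathbb Q}$.

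The class of a complete $d$-dimensional subvariety $Y$ defined over $\mathbb C$ also lies in $Z$. To see this, choose a projective resolution $\tilde Y\to Y$. Spread out $\tilde Y\to\mathcal A_{g,N,\mathbb C}$ to a smooth projective family over a smooth connected $\bar{\mathbb Q}$-variety. By Ehresmann's theorem all fibres have the same homology class in $\mathcal A_{g,N}(\mathbb C)$, and we may take the fibre over a $\bar{\mathbb Q}$-point.

It therefore suffices to prove that $\rho_N(Z)\subset pV$. Let $\bar Z$ be the image of $Z$ in

$$H_{2d}(\mathcal A_{g,N,\bar{\mathbb Q}},\mathbb Z_p)/p\subset H_{2d}(\mathcal A_{g,N,\bar{\mathbb Q}},\mathbb F_p).$$

Since $p\nmid N$, the scheme $\mathcal A_{g,N,W}$ has a smooth projective toroidal compactification over $W$, whose boundary is a relative normal crossings divisor [FC, IV.6.7 and V.5.8]. After refining the cone decomposition, the boundary has strict normal crossings. We are thus in Situation 3.4, with $U=\mathcal A_{g,N,\bar F}$.

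Choose an embedding $\bar{\mathbb Q}\subset\bar F$. It gives a homomorphism $I\to G_{\mathbb Q}$, and identifies $\bar Z$ with a subrepresentation of $\mathrm{Alg}_d(U)$. By Theorem 3.5, $\bar Z$ has no trivial constituent as a representation of $I$.

Now let $h\colon V_0\to\mathbb F_p$ be non-zero. The image of $Z$ in $V_h$ is a $G_{\mathbb Q}$-stable subspace. If it were non-zero, it would contain the trivial representation by Lemma 2.3(a). But it is a quotient of $\bar Z$, since $p$ kills $V_h$. So it is zero for every $h$, and Lemma 2.3(b) gives $\rho_N(Z)\subset pV$. ∎

*Proof of Theorem 1.2.* Condition (ii) implies (i). Indeed, choose a prime $N\ge3$ which is a primitive root modulo $p$. If $2g<p-1$, then $p$ divides none of the integers $N^i-1$ with $1\le i\le2g$. So it does not divide the order of $\mathrm{GL}_{2g}(\mathbb F_N)$.

Assume (i). There is a connected finite étale cover of $S$, of degree prime to $p$, over which $A[N]$ is constant. Pulling back multiplies $\deg(s_d(\mathbb E)\cap Y)$ by the degree of the cover. We may therefore assume that $A[N]$ is constant. The $N$-torsion of the dual abelian scheme $A^\vee$ is then constant too.

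Since $S$ is normal, $A$ admits a polarisation. By Zarhin's trick [Zar], $B=(A\times_SA^\vee)^4$ has a principal polarisation. Choosing a symplectic basis of $B[N]$, we obtain a morphism

$$f\colon S\to\mathcal A_{8g,N,\mathbb C}.$$

A polarisation is étale in characteristic zero, so the Hodge bundle of $B$ is isomorphic to $\mathbb E^{\oplus8}$. Theorem 2.2(c) gives

$$8\deg\big(s_d(\mathbb E)\cap Y\big)=d!\;c_H\big(\rho_N[f_*Y]\big).$$

The cycle $f_*Y$ is an integral combination of complete $d$-dimensional subvarieties. By Theorem 1.3, the right-hand side is divisible by $p$. As $p$ is odd, the assertion follows. ∎

**Remark 4.1.** The level structure allows us to work with a scheme. For $2g+1\ge p$ the stack $\mathcal A_g$ has stabilisers of order divisible by $p$. The special fibre of a closed substack can then have $\mathbb F_p$-cohomology in arbitrarily high degrees, and the proof of Claim 3.6 does not apply.

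### 4.2 Integral Hodge classes

*Proof of Corollary 1.4.* We take $k=6$, $d=11$ and $p=691$. Let $\Gamma_g(3)\subset\mathrm{Sp}_{2g}(\mathbb Z)$ be the principal congruence subgroup. Each component of $\mathcal A_{g,3}(\mathbb C)$ is a classifying space for it.

The boundary of the Satake compactification has codimension $g>23$. So $X$ avoids the boundary, and is smooth by Bertini's theorem. The Lefschetz theorem for general linear sections of smooth quasi-projective varieties [GM, II.1.2] gives

$$H_{22}(X,\mathbb Z)\simeq H_{22}(\Gamma_g(3),\mathbb Z). \tag{6}$$

In degrees less than $g-1$, the rational cohomology of $\Gamma_g(3)$ is generated by the Chern classes of $\mathbb E$ [Bor]. Hence $H^{22}(X,\mathbb Q)$ is spanned by algebraic classes. By the hard Lefschetz theorem, so is $H^{24}(X,\mathbb Q)$.

It remains to compare the topological and the algebraic values of $s_{11}(\mathbb E)$. The group $H_i(\mathrm{Sp}_{2g}(\mathbb Z),\mathbb Z)$ is stable for $g\ge2i+5$ [Cha, Corollary 4.5]. By Theorem 2.2, there is thus a class in $H_{22}(\mathrm{Sp}_{98}(\mathbb Z),\mathbb Z)$ on which $s_{11}(\mathbb E)$ takes a value prime to $691$.

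The index of $\Gamma_{49}(3)$ in $\mathrm{Sp}_{98}(\mathbb Z)$ is

$$3^{49^2}\prod_{i=1}^{49}(3^{2i}-1).$$

It is prime to $691$, because $3$ is a primitive root modulo $691$. Apply the transfer, push forward along $\Gamma_{49}(3)\subset\Gamma_g(3)$, and use (6). This shows that the homomorphism

$$H^{24}(X,\mathbb Z)/\mathrm{torsion}\simeq H_{22}(X,\mathbb Z)/\mathrm{torsion}\longrightarrow\mathbb Z/691,\qquad\gamma\mapsto\langle s_{11}(\mathbb E),\gamma\rangle,$$

is surjective. By Theorem 1.2, it vanishes on all algebraic classes. ∎

## A Notation

| Symbol | Meaning |
|---|---|
| $\mathbb E$ | Hodge bundle of an abelian scheme |
| $s_d$ | sum of the $d$-th powers of the Chern roots |
| $\mathcal A_{g,N}$ | Siegel moduli scheme of level $N$, see 4.1 |
| $V$, $V_0$ | $\mathrm{KSp}_{2d}(\mathbb Z;\mathbb Z_p)$ and the kernel of $c_H$, see Theorem 2.2 |
| $V_h$ | two-dimensional quotient of $V$, see (3) |
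| $\rho$, $\rho_N$ | maps from homology to $V$, see Theorem 2.2 and 4.1 |
| $W$, $F$, $C$ | $W(\bar{\mathbb F}_p)$, its fraction field, and a completed algebraic closure |
| $I$, $I_\infty$ | Galois groups, see Situation 3.1 |
| $R$ | $\bar{\mathbb F}_p[[u]]$ |
| $T(M)$ | representation attached to a Frobenius module, see 3.1 |
| $\mathrm{sp}$ | map from the cohomology of the special fibre, see 3.2 |
| $\mathrm{Alg}_d$ | span of the classes of complete subvarieties, see Situation 3.4 |
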